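\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Cylindrical singularities of the Ricci flow]{Unique continuation at cylindrical singularities of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Consider a Ricci flow on a closed manifold of dimension $n \geq 4$ which forms a singularity modeled on $S^{n-k} \times \mathbb{R}^k$ at time $T$. We prove that either the neck has length $(T-t)^{\frac{1}{d}+o(1)}$ for an integer $d \geq 2$, or an entire ball of definite size becomes singular at time $T$. The singular points of the first kind form a set of dimension at most $k-1$. We assume no symmetry, no sign of the curvature, and no bound for the blow-up rate.
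\end{abstract}
\maketitle

\section{Introduction}

A main reason for classifying Ricci solitons is to understand how the Ricci flow becomes singular. S.~Brendle \cite{Brendle1} showed that the Bryant soliton is the only non-flat, noncollapsed steady gradient soliton in dimension $3$; see \cite{Brendle2} and \cite{Chan-Lai} for extensions. This soliton appears when a cylindrical singularity degenerates. For each integer $d \geq 3$, S.~Angenent, J.~Isenberg, and D.~Knopf \cite{AIK} constructed rotationally symmetric flows which form a neck of length $(T-t)^{\frac{1}{d}}$, together with a Bryant cap of curvature $(T-t)^{-2+\frac{2}{d}}$. The nondegenerate neckpinch \cite{Angenent-Knopf} corresponds to $d=2$. It is natural to ask whether every cylindrical singularity has an order $d$ in this sense, and what happens if the order is infinite.

Without symmetry, it is known that cylindrical tangent flows are unique; this is due to T.~Colding and W.~Minicozzi \cite{Colding-Minicozzi}, H.~Fang and Y.~Li \cite{Fang-Li1}, and R.~Bamler and Y.~Lai \cite{Bamler-Lai}. Moreover, Fang and Li \cite{Fang-Li2} proved that the singular points modeled on $S^{n-k} \times \mathbb{R}^k$ form a $k$-rectifiable set, building on \cite{Bamler}. These results allow a singularity to be degenerate to infinite order, and they allow the singular set to be a Cantor set of positive $k$-dimensional measure. In this paper, we show that a cylindrical singularity of infinite order forces a whole ball to collapse, and that the remaining singular points form a set of lower dimension.

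Let $(M,g(t))$, $t \in [0,T)$, be a Ricci flow on a closed manifold of dimension $n \geq 4$, where $T < \infty$. We fix $1 \leq k \leq n-2$ and put $m=n-k$. Let $(S,g_S)$ be the round $m$-sphere with $\text{\rm Ric} = \frac{1}{2} g_S$, and let
\[\overline{g}(\tau) = (1-\tau) \, g_S + |dz|^2, \qquad \overline{g} = \overline{g}(0),\]
be the shrinking cylinder on $S \times \mathbb{R}^k$. We say that $(p,t)$ is the center of an $\varepsilon$-neck if there is a local diffeomorphism $F: S \times B_{1/\varepsilon} \to M$ such that $p \in F(S \times \{0\})$ and $(T-t)^{-1} F^*g(t)$ is $\varepsilon$-close to $\overline{g}$ in $C^{[1/\varepsilon]}$. Since $F$ need not be injective, quotients of the cylinder are included. Let $\Sigma_k$ be the set of all $p \in M$ such that, for every $\varepsilon>0$, the point $(p,t)$ is the center of an $\varepsilon$-neck for all $t$ close to $T$. By \cite{Bamler-Lai}, every singular point with tangent flow $S \times \mathbb{R}^k$ is represented by a point of $\Sigma_k$. We measure the length of the neck by
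\[L_\omega(p,t) = \sup \Big \{ L \leq 1: \Big | (T-t) \, R - \frac{m}{2} \Big | \leq \omega \text{ on } B_{g(t)}(p,L) \Big \}.\]

\begin{theorem}
\label{main.theorem}
For each $p \in \Sigma_k$, exactly one of the following statements holds.

(i) There is an integer $d \geq 2$ such that $L_\omega(p,t) = (T-t)^{\frac{1}{d}+o(1)}$ for all sufficiently small $\omega$. If $d \geq 3$, there are a nonzero homogeneous polynomial $P$ of degree $d$ on $\mathbb{R}^k$, a constant $c>0$, and local diffeomorphisms $F_t: S \times \{|z| < c \, (T-t)^{\frac{1}{d}}\} \to M$ such that $p \in F_t(S \times \{0\})$ and
\[F_t^*g(t) = (1+o(1)) \, \big ( (T-t+P(z)) \, g_S + |dz|^2 \big )\]
uniformly as $t \to T$.

(ii) We have $\liminf_{t \to T} L_\omega(p,t) > 0$ for every $\omega>0$. Moreover, there is a constant $c>0$ such that $B_{g(t)}(p,c) \subset \Sigma_k$ for all $t$ close to $T$.
\end{theorem}

In case (i), we say that $p$ has finite order $d$. The order controls the blow-up rate from below:

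\begin{corollary}
\label{type.II}
Suppose that $p$ has finite order $d \geq 3$, and that $P$ takes a negative value. (This is automatic if $d$ is odd.) Then
\[\limsup_{t \to T} \, (T-t)^{2-\frac{2}{d}} \, \sup_M R_{g(t)} > 0.\]
In particular, the singularity is of Type II.
\end{corollary}

We say that a subset of $M$ has parabolic dimension at most $\alpha$ if, for every $\alpha'>\alpha$, it is a countable union of sets $E$ with the following property: for some constant $C$ and all $t$, the set $E$ can be covered by $C \, (T-t)^{-\frac{\alpha'}{2}}$ balls of radius $C \sqrt{T-t}$ in $(M,g(t))$.

\begin{theorem}
\label{dimension.theorem}
The points of finite order in $\Sigma_k$ form a set of parabolic dimension at most $k-1$. If $k=1$, this set is a countable union of sets of diameter $O(\sqrt{T-t})$.
\end{theorem}

The bound $k-1$ is attained by the product of a neckpinch on $S^{m+1}$ with a flat torus, and case (ii) occurs on $S \times T^k$. In dimension $4$, we conclude that, outside the regions which collapse entirely, the singularities modeled on $S^2 \times \mathbb{R}^2$ form a set of dimension at most $1$, and those modeled on $S^3 \times \mathbb{R}$ are countable.

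These results are local, and they leave two questions open. We do not show that case (ii) forces all of $M$ to collapse, since the collapsing region might end at a singularity which is not cylindrical. Nor do we identify the Type II blow-up limits in Corollary \ref{type.II} with the Bryant soliton times a Euclidean factor.

Let us describe the argument. Heuristically, the sphere over the point $z$ disappears at a time $T(z)$, and we wish to show that $T(z)$ cannot be constant to infinite order unless it is constant. The usual expansion in Hermite functions is not suited to this, because the non-spherical modes decay at fixed rates and eventually dominate every mode of high order. Instead, we extend the metric holomorphically in $z$.

In Section \ref{charts}, we construct such extensions, and we follow them while $T-t$ is halved. Up to small errors, the deviation $a(z)$ of the squared radius is doubled, and the non-spherical part contracts.

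In Section \ref{finite.order}, we assume that a Taylor coefficient of $a$ is large compared to the errors. We show that this persists, and that $a$ is asymptotic to a homogeneous polynomial.

The main difficulty is to reach this situation. A solution of a parabolic equation on a real ball is holomorphic only on a domain with corners, and the three circles theorem is not sharp for the dilations of such a domain. In Section \ref{approximate}, we therefore introduce an approximate evolution. It is defined on arbitrary complex domains, and it stays close to the Ricci flow for a very long time. In Section \ref{dichotomy}, we run it on a family of domains for which the three circles theorem is sharp. We find that either the domain of holomorphy shrinks by a summable amount, or Section \ref{finite.order} applies. The proofs are completed in Sections \ref{proof.main} and \ref{proof.dimension}.

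Finally, we indicate some related work. Theorems \ref{main.theorem} and \ref{dimension.theorem} are modeled on results of M.~Herrero and J.~Vel\'azquez for the semilinear heat equation (see \cite{Herrero-Velazquez}, \cite{Velazquez1}, \cite{Velazquez2}), where there are no non-spherical modes. Unique continuation from a cylindrical model was studied by B.~Kotschwar and L.~Wang \cite{Kotschwar-Wang} for shrinking solitons, and by Y.~Huang and X.~Zhao \cite{Huang-Zhao} for the mean curvature flow. In these works, the whole solution is assumed to approach the cylinder to infinite order. The proof of Lemma \ref{extension} uses a parameter trick of Angenent \cite{Angenent}, and Lemma \ref{block} is a variant of the three annulus lemma of L.~Simon \cite{Simon}.

\section{Holomorphic coordinates on a neck}

\label{charts}

We denote by $B_r$ a ball in $\mathbb{R}^k$ and by $\mathbb{B}_r$ a ball in $\mathbb{C}^k$. For a small constant $\kappa>0$, to be fixed in Lemma \ref{extension}, we put
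\[D = \bigcup_{x \in B_1} \mathbb{B}_{\kappa(1-|x|)}(x).\]
This domain is convex, and $\mathbb{B}_\kappa \subset D \subset \mathbb{B}_1$. Hence $D$ contains the ball of radius $\kappa\varepsilon$ about each point of $(1-\varepsilon)D$.

Let $G$ be a metric on $S \times B_\rho$. Let $\Upsilon(\cdot,z)$ be the $L^2$-projection of $\frac{4(m-1)}{m} \, \text{\rm tr}_S \, G(\cdot,z)$ to the first spherical harmonics, and define
\[W(G) = G^{ij} \, (\Gamma_{ij}^l(G) - \Gamma_{ij}^l(\overline{g})) \, \partial_l + \nabla^S \Upsilon.\]
The first term is the DeTurck vector field. The second term serves to damp the conformal diffeomorphisms of $S$. We work with the equation
\begin{equation}
\label{deturck}
\partial_\tau G = -2 \, \text{\rm Ric}(G) + \mathscr{L}_{W(G)}(G), \qquad \tau \in [0,\tfrac{1}{2}].
\end{equation}
For $h = G - \overline{g}(\tau)$, this is a quasilinear parabolic system whose coefficients are independent of $z$ and holomorphic in $h$. The term involving $\Upsilon$ is of lower order, and it is local in $z$.

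Let $X$ be the space of complex symmetric two-tensors on $S \times \mathbb{R}^k$ which are independent of $z$ and of class $C^{2,\alpha}$. Each $u \in X$ can be written as $u = a \, g_S + \beta + v$, where $a \in \mathbb{C}$, $\beta$ is a constant bilinear form on $\mathbb{R}^k$, and $v$ is $L^2$-orthogonal to all tensors of these two types. We write $u = (a,\beta,v)$ and $|u| = \max \{|a|,|\beta|,\|v\|\}$. Let $Y$ be the corresponding parabolic H\"older space on $S \times [0,\frac{1}{2}]$.

We view $h$ as a function of $z$ with values in $Y$, and we denote by $u(z) \in X$ its initial value. For fixed $z$, we may regard (\ref{deturck}) as a parabolic system on $S$, with parameters $\partial_z h$ and $\partial_z^2 h$. By the Schauder estimates and the implicit function theorem, there is a holomorphic Lipschitz map $\Psi$, defined near $0$ and satisfying $\Psi(0)=0$, such that
\begin{equation}
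\label{fixed.point}
h(z) = \Psi \big ( u(z),\partial_z h(z),\partial_z^2 h(z) \big )
\end{equation}
whenever $h$ is a solution and $h(z)$, $\partial_z h(z)$, $\partial_z^2 h(z)$ are small in $Y$.

Let $\mathscr{T}: Y \to X$ be the map which evaluates a tensor at $\tau = \frac{1}{2}$ and multiplies its spherical, mixed, and axial components by $2$, $\sqrt{2}$, and $1$. This corresponds to doubling the metric and dilating $z$ by $\sqrt{2}$. We put $\Phi(u) = \mathscr{T} \Psi(u,0,0)$.

\begin{lemma}
\label{contraction}
We can choose the norm $\|v\|$ and a constant $\vartheta_0<1$ so that, if $u$ is small, then $\Phi(u) = (2a,\beta,0) + O(\|v\|)$ and the third component of $\Phi(u)$ has norm at most $\vartheta_0 \|v\|$.
\end{lemma}

\textbf{Proof.}
The metric $(1-\tau+a) \, g_S + |dz|^2 + \beta$ solves (\ref{deturck}). Hence $\Phi(a,\beta,0) = (2a,\beta,0)$. By Proposition \ref{spectrum}, $D\Phi(0)$ preserves the subspace $\{a=0, \, \beta=0\}$, and it is a strict contraction there for a suitable equivalent norm. The assertion follows by integrating $D\Phi$ along the segment from $(a,\beta,0)$ to $u$. \\

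\begin{lemma}
\label{gauge}
Given $\varepsilon_1>0$, there are $\delta_1,d_0>0$ with the following property. Let $F: S \times B_\rho \to M$ be a local diffeomorphism such that $|s^{-2} F^*g(t) - \overline{g}|_{C^{10}} \leq \delta_1$, where $t+\frac{s^2}{2} < T$. Then there are diffeomorphisms $\varphi_\tau$ of $S \times \mathbb{R}^k$, $\varepsilon_1$-close to $\varphi_0 = \text{\rm id}$, such that
\[G(\tau) = s^{-2} \, (F \circ \varphi_\tau)^* g(t+s^2\tau)\]
solves (\ref{deturck}) on $S \times B_{\rho-d_0}$. Moreover, $h = G-\overline{g}(\tau)$ has parabolic $C^{2,\alpha}$-norm at most $\varepsilon_1$.
\end{lemma}

\textbf{Proof.}
Let $\hat{g}(\tau) = s^{-2} F^*g(t+s^2\tau)$. We claim that $\hat{g}(\tau)$ is as close as we like to $\overline{g}(\tau)$ in $C^7$, provided that $\delta_1$ is small and we stay far from the boundary. To see this, consider a sequence with $\delta_1 \to 0$, based at points whose distance from the boundary tends to infinity. The flow is noncollapsed by \cite{Perelman}. The pseudolocality theorem (\cite{Perelman}, Theorem 10.3, and \cite{Lu}) states that a curvature bound and a lower volume bound on a ball imply a curvature bound on a smaller ball for a definite time. Together with Shi's estimates, this shows that a subsequence converges on a short time interval to a complete solution with bounded curvature and initial metric $\overline{g}$. By \cite{Chen-Zhu}, the limit is $\overline{g}(\tau)$. Repeating this argument finitely many times, we reach $\tau = \frac{1}{2}$. This proves the claim.

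Using a cutoff function, we extend $\hat{g}(\tau)$ to $S \times \mathbb{R}^k$ so that it stays close to $\overline{g}(\tau)$. We then solve
\[\partial_\tau \varphi = d\varphi \big ( W(\varphi^* \hat{g}) \big ), \qquad \varphi_0 = \text{\rm id}.\]
For $\hat{g} = \overline{g}(\tau)$, the identity is a solution, and the linearized equation is the heat equation for vector fields, up to terms of lower order. Hence the implicit function theorem gives a solution close to the identity in $C^{3,\alpha}$. The metric $\varphi^* \hat{g}$ solves (\ref{deturck}) wherever $\hat{g}$ solves the Ricci flow. \\

\begin{lemma}
\label{extension}
We can fix $\kappa$, $\varepsilon_1$, and $d_1$ so that the following holds in the setting of Lemma \ref{gauge}.

(i) If the initial value of $h$ extends to a holomorphic map $u: \rho D \to X$ with $|u| \leq \delta_1$, then $h$ extends to a holomorphic map $(\rho-d_1)D \to Y$. The extension satisfies (\ref{fixed.point}) at distance at least $d_1$ from the boundary.

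(ii) Let $\rho_0$ and $\eta$ be given. If $F$ defines an $\varepsilon$-neck and $\varepsilon$ is sufficiently small, then $h|_{\tau=\frac{1}{2}}$ extends to a holomorphic map $\mathbb{B}_{\rho_0} \to X$ of norm at most $\eta$.
\end{lemma}

\textbf{Proof.}
(i) We multiply $h$ by a cutoff function which equals $1$ on $B_{\rho-\frac{d_1}{4}}$. This gives a solution $\tilde{h}$ on $S \times \mathbb{R}^k$ of an inhomogeneous version of (\ref{deturck}). The inhomogeneous term $f$ is of size $O(\varepsilon_1)$ and vanishes on $B_{\rho-\frac{d_1}{4}}$. Choose a smooth function $\chi \geq 0$, with derivatives of size $O(\kappa)$, such that
\[\kappa \, (\rho-d_1-|x|) \leq \chi(x) \leq \kappa \, \Big ( \rho-\frac{d_1}{2}-|x| \Big )_+.\]
For $\xi \in \mathbb{B}_1$, we substitute $z = x + \chi(x) \, \xi$. In other words, we replace $\partial_z$ by $(I+\nabla\chi \otimes \xi)^{-1} \partial_x$ in the equations for the components of $\tilde{h}$. We keep $f$, and we prescribe the initial value $u(x+\chi(x)\xi)$ where $\chi>0$, and $\tilde{h}(x)|_{\tau=0}$ elsewhere.

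The linear part of this system differs from the original one by $O(\kappa)$. By Cauchy's estimate, the data are of size $O(\varepsilon_1+\delta_1)$, and we may assume $\delta_1 \leq \varepsilon_1$. If $\kappa$ and $\varepsilon_1$ are small, the contraction mapping principle gives a unique small solution $h_\xi$. It is of size $O(\varepsilon_1)$ and holomorphic in $\xi$.

If $\xi$ is real, uniqueness implies that $h_\xi(x) = \tilde{h}(x+\chi(x)\xi)$. Therefore, $h$ extends holomorphically to each ball $\mathbb{B}_{\chi(x)}(x)$. If two such balls intersect, their intersection is convex and contains an open subset of $\mathbb{R}^k$. So the extensions agree, and the balls cover $(\rho-d_1)D$. The equation persists by analytic continuation, and the derivatives of $h$ are small by Cauchy's estimate. This gives (\ref{fixed.point}).

(ii) We use the substitution $z = x+2\tau\chi(x)\xi$, where $\chi$ has compact support, $\chi(0) = \rho_0$, and the derivatives of $\chi$ are $O(\kappa)$. This leaves the initial value unchanged and adds a first order term of size $O(\rho_0)$. The Schauder constant now depends on $\rho_0$, but the data are arbitrarily small by Lemma \ref{gauge}. We argue as above and evaluate at $x=0$, $\tau = \frac{1}{2}$. \\

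A \textit{chart} at $(p,t)$ of size $\rho$ and scale $s$ is a local diffeomorphism $F: S \times B_\rho \to M$ such that $p \in F(S \times \{0\})$, the tensor $s^{-2} F^*g(t) - \overline{g}$ has $C^{10}$-norm at most $\delta_1$, and this tensor extends to a holomorphic map $u = (a,\beta,v): \rho D \to X$ with
\[a(0) = 0, \qquad \beta(0) = 0.\]
We fix a constant $\delta \ll \delta_1$, and we call the chart \textit{admissible} if $|u| \leq \delta$. A chart can be restricted to any smaller size. By Cauchy's estimate, an admissible chart satisfies
\begin{equation}
\label{scalar}
s^2 \, R = \frac{m}{2(1+a(z))} + O \Big ( \sup \|v\| + \frac{1}{\rho} \Big ) \qquad \text{on } S \times B_{\rho/4}.
\end{equation}

\begin{proposition}
\label{step}
There are constants $c,C>0$ and $\vartheta \in (0.95,1)$ with the following property. Consider an admissible chart at $(p,t)$ with $t+\frac{s^2}{2} < T$. Let $0 < \varepsilon \leq \frac{1}{2}$, and suppose that
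\[\sup \|v\| + \frac{1}{\varepsilon\rho} \leq \eta \leq c \, \varepsilon.\]
Then there is a chart $F_+$ at $(p,t+\frac{s^2}{2})$ of size $\sqrt{2} \, (1-\varepsilon) \rho$ and scale $s_+$, where $s_+^2 = (1+O(\eta)) \frac{s^2}{2}$, such that:

(i) $|a_+(\sqrt{2} z) - 2a(z)| + |\beta_+(\sqrt{2} z) - \beta(z)| \leq C\eta/\varepsilon$ for $z \in (1-\varepsilon)\rho D$.

(ii) $\sup \|v_+\| \leq \vartheta \, \sup \|v\| + C/(\varepsilon\rho)$.

(iii) If $|z| \leq \frac{\rho}{4}$, then $F(y,z) = F_+(y_+,z_+)$, where $z_+ = \sqrt{2} \, (I+O(\eta)) \, z + O(1)$.

(iv) On $S \times B_{\rho/4}$, the metric $G(\tau)$ is $O(\eta)$-close in $C^2$ to $(1-\tau+a(z)) \, g_S + |dz|^2 + \beta(z)$.
\end{proposition}

\textbf{Proof.}
We apply Lemmas \ref{gauge} and \ref{extension}. Since $\varepsilon\rho \geq \frac{1}{c}$, the solution $h$ is holomorphic and bounded on $(1-\frac{\varepsilon}{4})\rho D$. By Cauchy's estimate, its first two derivatives are $O(\frac{1}{\varepsilon\rho})$ on $(1-\frac{\varepsilon}{2})\rho D$. Hence (\ref{fixed.point}) implies (iv), as well as
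\begin{equation}
\label{pointwise}
\mathscr{T}h(z) = \Phi(u(z)) + O \Big ( \frac{1}{\varepsilon\rho} \Big ) \qquad \text{on } \Big ( 1-\frac{\varepsilon}{2} \Big ) \rho D.
\end{equation}
We may write $p = F(\varphi_{\frac{1}{2}}(y_0,z_0))$ with $|z_0| \leq 1$. For a real matrix $A$ and a number $\mu>0$, let
\[F_+(y,\sqrt{2} z) = F \big ( \varphi_{\frac{1}{2}}(y,z_0+Az) \big ), \qquad s_+^2 = \frac{s^2}{2\mu}.\]
Then
\begin{equation}
\label{new.data}
\overline{g} + u_+(\sqrt{2} z) = \mu \, A^* \big ( \overline{g} + \mathscr{T}h(z_0+Az) \big ),
\end{equation}
where $A^*$ acts on the axial indices. Since $a(0)=0$ and $\beta(0)=0$, we have $\mathscr{T}h(z_0) = O(\eta)$. Thus we can choose $\mu = 1+O(\eta)$ and $A = I+O(\eta)$ so that $a_+(0)=0$ and $\beta_+(0)=0$.

If $z \in (1-\varepsilon)\rho D$, the point $z_0+Az$ has distance at most $C\eta\rho \leq \frac{\kappa\varepsilon\rho}{4}$ from $z$. Consequently, $u(z_0+Az) = u(z) + O(\eta/\varepsilon)$. Now (i) and (ii) follow from (\ref{pointwise}), (\ref{new.data}), and Lemma \ref{contraction}, and (iii) is clear. Finally, interior estimates for (\ref{deturck}) show that the new chart has $C^{10}$-norm at most $C(\delta+\eta) \leq \frac{\delta_1}{2}$. \\

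We refer to this construction as a \textit{step} with margin $\varepsilon$ and error $\eta$. A chart obtained by a step can be \textit{recentered} at any real point $z$ with $|z| \leq \frac{\rho}{4}$. To do so, we translate $z$ to the origin, and we restore the normalization by multiplying $s^2$ by $1+a(z)$ and composing with a linear map of the form $I+O(\delta)$.

For a small constant $\varepsilon_*$, to be fixed in Lemma \ref{neck}, let $\Sigma(t_0)$ be the set of all $p \in \Sigma_k$ such that $(p,t)$ is the center of an $\varepsilon_*$-neck for every $t \geq t_0$. Each point of $\Sigma_k$ lies in $\Sigma(t_0)$ for some $t_0$. If $p \in \Sigma(t_0)$ and $t \geq t_0$, then (\ref{scalar}) shows that $s^2$ is close to $T-t$ for every chart at $(p,t)$ with small error. Hence the condition $t+\frac{s^2}{2}<T$ holds automatically. Moreover, $t \to T$ along any infinite sequence of steps.

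\section{Charts of finite order}

\label{finite.order}

In an admissible chart, we write $a(z) = \sum_{l \geq 1} a^{[l]}(z/\rho)$, where $a^{[l]}$ is a homogeneous polynomial of degree $l$. The norm of a polynomial will be its supremum on $\mathbb{B}_1$. Then $|a^{[l]}| \leq \delta\kappa^{-l}$.

Let $\Gamma$ be a large constant. For $N \geq 1$ and $0 < \theta \leq \frac{1}{5N}$, we define
\[\Lambda = \frac{\Gamma^N}{\theta}, \qquad \eta_* = (10 \, \Gamma^2)^{-2\Gamma}, \qquad \eta(N,\theta) = \min \{\Lambda^{-\Gamma N},\eta_*\}.\]
An admissible chart has \textit{type} $(N,\theta)$ if $\max_{l \leq N} |a^{[l]}| \geq \theta\delta$. It has \textit{precision} $\eta$ if $\sup \|v\| \leq \eta$ and $\rho \geq \eta^{-2}$. It has \textit{order at most} $N$ if, for some $\theta$, it has type $(N,\theta)$ and precision $\eta(N,\theta)$. Note that $\eta(1,\frac{1}{5}) = \eta(2,\frac{1}{10}) = \eta_*$.

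\begin{lemma}
\label{block}
Let $p \in \Sigma(t_0)$ and $t \geq t_0$. Consider a chart at $(p,t)$ of type $(N,\theta)$ and precision $\eta = \eta(N,\theta)$. After a restriction and $\ell \geq 1$ steps, where $2^\ell \leq \Lambda^{N+1}$, we obtain an admissible chart of type $(N,\frac{1}{5N})$ with $\sup \|v_+\| \leq \eta$ and size $\rho_+ \geq \eta^{-1}$. If $N=1$, then $\rho_+ \leq \frac{\rho}{2}$. If $N \geq 3$, then either $\rho_+ \geq 2\rho$, or the new chart has type $(2,\frac{1}{10})$.
\end{lemma}

\textbf{Proof.}
We restrict the chart to size $\rho/\Lambda$. By the Schwarz lemma, we then have $|a|,|\beta| \leq \frac{\delta}{\kappa\Lambda}$. We take steps with margin $\frac{1}{\Lambda}$ until $\sup |a| > \frac{\delta}{3}$ for the first time. After $j$ steps, the size is $2^{\frac{j}{2}} \varrho_j \rho$, where $\varrho_j = \Lambda^{-1} (1-\Lambda^{-1})^j$.

As long as $2^j \leq 2\Lambda^{N+1}$, we have $\varrho_j \geq \frac{1}{2\Lambda}$. Using Proposition \ref{step} and induction, we obtain
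\[\sup \|v_j\| \leq \vartheta^j \, \sup \|v\| + \frac{C\Lambda^2}{\rho}.\]
Thus $\sup \|v_j\| \leq \eta$, and each step has error at most $\hat{\eta} = \sup \|v\| + C\Lambda^2/\rho \leq 2\eta$. Moreover,
\begin{equation}
\label{block.estimate}
a_j(2^{\frac{j}{2}} z) = 2^j \big ( a(z) + O(\Lambda\hat{\eta}) \big ), \qquad \beta_j(2^{\frac{j}{2}} z) = \beta(z) + O(j\Lambda\hat{\eta})
\end{equation}
on $\varrho_j \rho D$. In particular, the charts remain admissible.

By Cauchy's estimate, the supremum of $|a|$ on $\varrho_j \rho D$ is at least $\theta\delta \, (\frac{\kappa}{2\Lambda})^N$. Therefore, the process stops after $\ell$ steps, where
\[2^\ell \leq \frac{1}{\theta} \, \Big ( \frac{2\Lambda}{\kappa} \Big )^N \leq \Lambda^{N+1}.\]
The terms of degree greater than $N$ contribute at most
\[2^\ell \sum_{l>N} \delta \, (\kappa\Lambda)^{-l} \leq \frac{2\delta}{\kappa} \, \Big ( \frac{2}{\kappa^2 \, \Gamma} \Big )^N \leq \frac{\delta}{20}\]
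to $a_\ell$. On the other hand, (\ref{block.estimate}) gives
\begin{equation}
\label{coefficients}
a_\ell^{[l]} = 2^\ell \varrho_\ell^l \, a^{[l]} + O(\kappa^{-l} \Lambda^{N+2} \hat{\eta}).
\end{equation}
For $l \leq N$, the error is negligible. Since $\sup |a_\ell| > \frac{\delta}{3}$, we conclude that $\sum_{l \leq N} |a_\ell^{[l]}| \geq \frac{\delta}{5}$. Thus the new chart has type $(N,\frac{1}{5N})$, and $\rho_+ \geq \frac{\rho}{2\Lambda} \geq \eta^{-1}$.

If $N=1$, then $\rho_+ \leq 2^{\frac{\ell}{2}} \rho/\Lambda \leq (\frac{2}{\kappa\Gamma})^{\frac{1}{2}} \rho \leq \frac{\rho}{2}$. Suppose finally that $N \geq 3$. If $2^\ell > 16\Lambda^2$, then $\rho_+ \geq 2\rho$. Otherwise, the terms of degree at least $3$ contribute at most $32 \delta \kappa^{-3} \Lambda^{-1} \leq \frac{\delta}{20}$, and the new chart has type $(2,\frac{1}{10})$. \\

\begin{lemma}
\label{neck}
Consider a chart at $(p,t)$ of type $(2,\frac{1}{10})$ with $\sup \|v\| \leq \eta_*$ and $\rho \geq \eta_*^{-1}$. If $(p,t)$ is the center of an $\varepsilon$-neck and $\varepsilon$ is small, then $\rho \geq c/\varepsilon$. In particular, we can fix $\varepsilon_*$ so that the chart has precision $\eta_*$ whenever $\varepsilon \leq \varepsilon_*$.
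\end{lemma}

\textbf{Proof.}
A holomorphic function on $D$ which vanishes on $B_{1/4}$ is zero. By Montel's theorem, there is a real point $z \in B_{\rho/4}$ with $|a(z)| \geq c_0\delta$, where $c_0$ depends only on $\kappa$ and $k$. If $\Gamma$ is large, then $\eta_* \ll c_0\delta$. By (\ref{scalar}), the scalar curvature varies by a definite factor within distance $C\rho s$ of $p$. On an $\varepsilon$-neck, this is only possible if $\rho \geq c/\varepsilon$. \\

\begin{proposition}
\label{asymptotics}
Let $p \in \Sigma(t_0)$, and suppose that there is a chart of finite order at $(p,t)$ for some $t \geq t_0$. Let $d$ be the smallest order which occurs. Then $d \geq 2$. Moreover, there is an infinite sequence of admissible charts at points $(p,t_j)$, each obtained from the previous one by a restriction and a step with error $\eta_j$, with the following properties. Here $Q_j(z) = a_j^{[d]}(z/\rho_j)$, and the constants may depend on $p$.

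(i) $\rho_j \to \infty$, $\eta_j \leq C\rho_j^{-c}$, and $\sup |\beta_j| \to 0$.

(ii) $c \leq \rho_j^d \, |Q_j| \leq C$, and $a_j-Q_j \to 0$ uniformly on $\mathbb{B}_{\kappa\rho_j/2}$.

(iii) $Q_{j+1} = 2^{1-\frac{d}{2}} \big ( Q_j + O(\eta_j) \, |Q_j| \big )$.
\end{proposition}

\textbf{Proof.}
We apply Lemma \ref{block} repeatedly, with $N=d$. If $d \leq 2$, each new chart has precision $\eta_*$ by Lemma \ref{neck}, so the process never ends. For $d=1$, this is impossible, since the size is at least halved each time. For $d=2$, Lemma \ref{neck} shows that the sizes tend to infinity. If $d \geq 3$, no new chart can have type $(2,\frac{1}{10})$, for it would have order at most $2$ by Lemma \ref{neck}. Hence the size is at least doubled each time, the precision is preserved, and again the process never ends.

We refer to each application of Lemma \ref{block} as a block. After the first block, $\Lambda = 5d \, \Gamma^d$ is fixed, and the number of steps in a block is bounded. Thus $\rho_j \to \infty$. Since $\rho_{j+1} \leq \sqrt{2} \rho_j$ and $\sup \|v_{j+1}\| \leq \vartheta \sup \|v_j\| + C/\rho_j$, we obtain $\eta_j \leq C\rho_j^{-c}$. By (\ref{block.estimate}), each block multiplies $\sup |\beta|$ by at most $\frac{1}{\kappa\Lambda}$, up to an error $o(1)$. This proves (i).

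Consider the charts at the ends of the blocks. If $l<d$, then $a^{[l]} \to 0$; otherwise, some chart would have order at most $l$. Consequently, $|a^{[d]}| \geq \frac{\delta}{5d}$ eventually. Using (\ref{coefficients}), we deduce that $2^\ell \varrho_\ell^d \leq 5d \, \kappa^{-d} + o(1)$. If $l>d$, it follows that each block multiplies $|a^{[l]}|$ by at most $\frac{1}{2}$, up to an error $o(1)$. Hence $a^{[l]} \to 0$ for all $l \neq d$. This proves (ii) at the ends of the blocks, and (\ref{block.estimate}) gives (ii) in general. Finally, (iii) follows from (ii), Proposition \ref{step} (i), and Cauchy's estimate. \\

Combining (ii) and (iii), we obtain
\begin{equation}
\label{growth}
\log_2 \frac{\rho_i}{\rho_j} = \Big ( \frac{1}{2}-\frac{1}{d} \Big ) (i-j) + O \Big ( 1+\sum_{l=j}^i \eta_l \Big ) \qquad \text{for } i \geq j.
\end{equation}

\section{An approximate evolution on complex domains}

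\label{approximate}

Let $\Omega \subset \mathbb{C}^k$ be open, and let $u^*: \Omega \to X$ be holomorphic with $|u^*| \leq \delta$. We define $h^{(0)} = 0$ and
\[h^{(i+1)} = \Psi \big ( u^*,\partial_z h^{(i)},\partial_z^2 h^{(i)} \big ).\]
We consider $h^{(i)}$ only at distance greater than $id_2$ from $\partial\Omega$. Here $d_2 \geq d_1$ is a constant, chosen so large that Cauchy's estimate makes each iteration a contraction by the factor $\frac{1}{2}$. In particular, $|h^{(i)}| \leq C\delta$.

Given an integer $K$ and real parameters $z_0,A,\mu$, we define $u_+^*$ by the formula (\ref{new.data}), with $h$ replaced by $h^{(K)}$. We call this an \textit{approximate step}.

\begin{lemma}
\label{shadow}
Suppose that $\Omega \subset \mathbb{B}_\rho$, and that $\Omega' \subset \Omega$ has distance at least $\frac{\kappa\varepsilon\rho}{6}$ from $\partial\Omega$. Suppose that $\sup \|v^*\| + \frac{1}{\varepsilon\rho} \leq \eta \leq c\varepsilon$, $K \leq c\varepsilon\rho$, $|z_0| \leq 1$, and $|A-I|+|\mu-1| \leq C\eta$. Then $u_+^*$ is holomorphic on $\sqrt{2} \, \Omega'$, and it satisfies the estimates (i) and (ii) of Proposition \ref{step}.

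Suppose in addition that $z_0,A,\mu$ are the parameters of a step with margin $\frac{\varepsilon}{2}$, applied to a chart of size $\rho'$ with data $u$. If $\rho' D \subset \Omega$ and $K \leq c\varepsilon\rho'$, then
\[|u_+-u_+^*| \leq C \, \sup_{\rho' D} |u-u^*| + C \, 2^{-K}\]
on the domain of the new chart.
\end{lemma}

\textbf{Proof.}
The function $h^{(K-1)}$ is holomorphic and bounded on a ball of radius $\frac{\kappa\varepsilon\rho}{12}$ about each point of $\Omega'$. Hence $h^{(K)}$ satisfies (\ref{pointwise}) on the concentric ball of half the radius. The proof of (i) and (ii) used nothing else.

For the second statement, we compare the definition of $h^{(i+1)}$ with (\ref{fixed.point}). If $\mathbb{B}$ is a ball on which both identities hold, then
\[\sup_{\mathbb{B}'} |h-h^{(i+1)}| \leq C \, \sup |u-u^*| + \frac{1}{2} \, \sup_{\mathbb{B}} |h-h^{(i)}|,\]
where $\mathbb{B}'$ is obtained by decreasing the radius by $d_2$. We iterate this inequality $K$ times, starting from the ball of radius $Kd_2$ about $z_0+Az$. \\

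We next introduce the domains on which we will take approximate steps. For $\sigma \geq 0$, let $\Omega_\sigma$ be the set of all points $\psi(w)$, where $\psi$ is a holomorphic map from the unit disk to $D$, $\psi(0)=0$, and $|w| < e^{-\sigma}$. We put $\gamma = \frac{2}{\kappa}$.

\begin{lemma}
\label{domains}
(i) $\mathbb{B}_{\kappa e^{-\sigma}} \subset \Omega_\sigma \subset \mathbb{B}_{e^{-\sigma}}$.

(ii) If $0 < \varepsilon \leq 1$, then $\Omega_\sigma$ contains the ball of radius $\frac{\kappa\varepsilon}{6} e^{-\sigma}$ about each point of $\Omega_{\sigma+\varepsilon}$. In particular, $\Omega_\sigma$ is open.

(iii) If $0 < x < 1$ and $\sigma \leq x^\gamma$, then $(1-x)D \subset \Omega_\sigma$.

(iv) If $a$ is bounded and holomorphic on $\Omega_{\sigma_0}$, then $\log \sup_{\Omega_\sigma} |a|$ is a convex function of $\sigma \geq \sigma_0$.
\end{lemma}

\textbf{Proof.}
For (i), we use linear maps $\psi$ and the Schwarz lemma.

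To prove (ii), we write a point of $\Omega_{\sigma+\varepsilon}$ as $\psi(e^{-\varepsilon} w_1)$, where $\frac{1}{2} e^{-\sigma} \leq |w_1| < e^{-\sigma}$. If $\lambda$ is a real linear function with $\lambda<1$ on $D$, then $1-\lambda \circ \psi$ is a positive harmonic function which equals $1$ at the origin. By Harnack's inequality, the map $w \mapsto \psi(e^{-\varepsilon} w)$ takes values in $(1-\frac{\varepsilon}{3}) \overline{D}$. If $|\xi| < \frac{\kappa\varepsilon}{6} e^{-\sigma}$, we may add $w\xi/w_1$ to this map without leaving $D$. Evaluating at $w_1$ gives (ii).

To prove (iii), let $0 \neq \zeta \in D$. The convex planar domain $\{\lambda \in \mathbb{C}: \lambda\zeta \in D\}$ contains the disk of radius $\kappa(1-\lambda)$ about each $\lambda \in [0,1]$. Hence the hyperbolic distance from $0$ to $1-x$ in this domain is at most $\gamma \log \frac{1}{x}$. Using the Riemann map, we obtain $(1-x)\zeta = \psi(w)$ with $|w| \leq 1-x^\gamma < e^{-\sigma}$.

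Finally, Hadamard's three circles theorem applies to each function $a \circ \psi$, and a supremum of convex functions is convex. This proves (iv). \\

\section{The dichotomy}

\label{dichotomy}

In this section, we fix $p \in \Sigma(t_0)$, and we only consider times $t \geq t_0$. We put $\vartheta_1 = \frac{1+\vartheta}{2}$ and $\delta' = \frac{\delta}{2}$.

\begin{proposition}
\label{long.step}
Let $J$ be a sufficiently large integer, and let $\varepsilon = J^{-\gamma-2}$. Consider a chart at $(p,t)$ with
\[\rho \geq \varepsilon^{-6}, \qquad \|v\| \leq \varepsilon^5, \qquad |a|,|\beta| \leq \delta'.\]
Then one of the following holds.

(i) There is a chart of finite order at $(p,t')$ for some $t' \geq t$.

(ii) We can take $J$ steps, with margin $\frac{\varepsilon}{2}$ and errors at most $C\vartheta_1^j \varepsilon^5$, through admissible charts of size $\rho_j \geq (1-\frac{2}{J}) \, 2^{\frac{j}{2}} \rho$. The last chart satisfies $|a_J| \leq \delta'$, $\|v_J\| \leq C\vartheta_1^J \varepsilon^5$, and $\sup |\beta_J| \leq \sup |\beta| + C\varepsilon^4$.
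\end{proposition}

\textbf{Proof.}
We take steps and approximate steps simultaneously, using the same parameters $z_0,A,\mu$ for both, and $K = [\varepsilon^{-4}]$. After $j$ steps, we use the variable $\zeta = 2^{-\frac{j}{2}} z/\rho$. In this variable, the data $u_j$ of the chart will be defined on $r_j D$, and the approximate data $u_j^*$ on $\Omega_{\sigma_j}$. We begin with $u_0^* = u$ and $\sigma_0 = 0$. Let
\[M_j(\sigma) = \sup_{\Omega_\sigma} |a_j^*|.\]
We will take at most $\varepsilon^{-3}$ steps, and we will arrange that
\begin{equation}
\label{conditions}
\begin{split}
&\sigma_{j+1} \geq \sigma_j+\varepsilon, \qquad 2^{\frac{j}{2}} e^{-\sigma_j} \geq \tfrac{1}{2} \, (1.1)^j, \qquad M_j(\sigma_j) \leq \delta', \\
&r_{j+1} \leq e^{-\varepsilon} r_j, \qquad r_j \geq \kappa e^{-\sigma_j}, \qquad r_j D \subset \Omega_{\sigma_j}.
\end{split}
\end{equation}
As long as these conditions hold, we can apply Proposition \ref{step}, Lemma \ref{shadow}, and Lemma \ref{domains} (i) and (ii). By induction, $\|v_j\|$, $\|v_j^*\|$, and the errors are at most $C\vartheta_1^j \varepsilon^5$. Moreover,
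\begin{equation}
\label{doubling}
|a_{j+1}^*-2a_j^*| + |\beta_{j+1}^*-\beta_j^*| \leq E_j := C\vartheta_1^j \varepsilon^4 \qquad \text{on } \Omega_{\sigma_j+\varepsilon},
\end{equation}
and
\begin{equation}
\label{closeness}
|u_j-u_j^*| \leq C^j \, 2^{-K} \leq 2^{-\frac{K}{2}} \qquad \text{on } r_j D.
\end{equation}
In particular, the charts remain admissible.

\textit{Phase 1:} As long as $j<J$ and $M_j(\sigma_j+2\varepsilon) \leq \frac{\delta'}{3}$, we put $\sigma_{j+1} = \sigma_j+2\varepsilon$. In this phase, we take $r_j = (1-\frac{1}{J}) \, e^{-\sigma_j}$. Since $\sigma_j \leq 2J\varepsilon \leq J^{-\gamma}$, Lemma \ref{domains} (iii) shows that $r_j D \subset \Omega_{\sigma_j}$. By (\ref{doubling}), we have $M_{j+1}(\sigma_{j+1}) \leq \frac{3}{4} \delta'$. Thus (\ref{conditions}) holds. If we reach $j=J$, then statement (ii) follows.

\textit{Phase 2:} Suppose instead that $M_j(\sigma_j+2\varepsilon) > \frac{\delta'}{3}$ for some $j<J$. We replace $\sigma_j$ by $\sigma_j+2\varepsilon$, and from now on we take $r_j = \kappa e^{-\sigma_j}$. Let
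\[q_j = \frac{M_j(\sigma_j+\varepsilon)}{M_j(\sigma_j)}.\]
By Lemma \ref{domains} (iv), we have $q_j \geq 3^{-\frac{1}{2}} > 0.57$ at the beginning of this phase. We will maintain the inequalities
\begin{equation}
\label{invariant}
\frac{\delta'}{4} \leq M_j(\sigma_j) \leq \delta', \qquad q_j \geq 0.55.
\end{equation}
We stop if $M_j(\sigma_j+\frac{1}{4}) \geq \frac{\delta'}{3}$, or if $j = [\varepsilon^{-3}]$. Otherwise, let $\sigma_{j+1}$ be the smallest number $\sigma \geq \sigma_j+\varepsilon$ with $M_{j+1}(\sigma) \leq \delta'$. By (\ref{doubling}), we have $\sigma_{j+1} \leq \sigma_j+\frac{1}{4}$. Since $\sqrt{2} \, e^{-\frac{1}{4}} > 1.1$, the conditions (\ref{conditions}) are preserved. Furthermore,
\[M_{j+1}(\sigma_j+\varepsilon) \geq 2q_j \, M_j(\sigma_j) - E_j \geq \frac{\delta'}{4}.\]
Hence $M_{j+1}(\sigma_{j+1}) \geq \frac{\delta'}{4}$. By convexity, $M_j(\sigma_{j+1}+\varepsilon) \geq q_j \, M_j(\sigma_{j+1})$. Using (\ref{doubling}) again, we obtain $q_{j+1} \geq q_j - CE_j$. Since $\sum_j E_j \leq C\varepsilon^4$, the inequalities (\ref{invariant}) persist.

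We claim that the chart at which we stop has finite order. Let $\sigma = \log \frac{2}{\kappa^2}$, so that $\Omega_{\sigma_j+\sigma} \subset \mathbb{B}_{\kappa r_j/2}$. Convexity gives $M_j(\sigma_j+\sigma) \geq 2e^{-\nu} \delta$, where $\nu = C$ if we stopped for the first reason, and $\nu = C/\varepsilon$ if we stopped for the second. By (\ref{closeness}), the chart itself satisfies
\[\sum_{l \geq 1} \Big ( \frac{\kappa}{2} \Big )^l \, |a_j^{[l]}| \geq e^{-\nu} \delta.\]
Let $N = [2\nu]+2$. The terms with $l>N$ contribute at most $2^{-N} \delta \leq \frac{1}{2} e^{-\nu} \delta$. Therefore, the chart has type $(N,\theta)$ with $\theta = \frac{e^{-\nu}}{5N}$, and we have $\eta(N,\theta) \geq e^{-C\nu^2}$. On the other hand,
\[\|v_j\| \leq C\vartheta_1^j \varepsilon^5, \qquad \rho_j \geq \frac{\kappa}{2} \, (1.1)^j \, \varepsilon^{-6}.\]
In the first case, $\nu$ is bounded. In the second case, $\nu^2 = C\varepsilon^{-2}$ is much smaller than $j = [\varepsilon^{-3}]$. In either case, the chart has precision $\eta(N,\theta)$ if $J$ is large. This proves (i). \\

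\begin{corollary}
\label{infinite.order}
If there is no chart of finite order at $(p,t)$ for any $t \geq t_0$, then statement (ii) of Theorem \ref{main.theorem} holds.
\end{corollary}

\textbf{Proof.}
Let $J_0$ be large. Using Lemma \ref{extension} (ii) and normalizing as in (\ref{new.data}), we find a chart which satisfies the assumptions of Proposition \ref{long.step} for $J=J_0$, as well as $|\beta| \leq \frac{\delta}{4}$. The chart produced by that proposition satisfies its assumptions with $J$ replaced by $2J$. Hence we can apply it with $J = J_0,2J_0,4J_0,\hdots$; the total increase of $\sup |\beta|$ is less than $\frac{\delta}{4}$.

This gives an infinite sequence of admissible charts at points $(p,t_j)$. Since $\prod_i (1-2^{1-i} J_0^{-1}) > 0$, the sequence $2^{-\frac{j}{2}} \rho_j$ has a positive limit. The errors $\eta_j$, divided by the margins $\varepsilon_j$, are summable. In particular, $\rho_j s_j$ has a positive limit. Iterating Proposition \ref{step} (i) and using the bound $|a_{j+i}| \leq \delta$, we obtain
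\[|a_j| \leq C \sum_{i \geq 0} 2^{-i} \, \frac{\eta_{j+i}}{\varepsilon_{j+i}} \to 0 \qquad \text{on } \tfrac{1}{2} \rho_j D.\]
By (\ref{scalar}), we have $s_j^2 = (1+o(1)) (T-t_j)$. Hence Proposition \ref{step} (iv) shows that $\liminf_{t \to T} L_\omega(p,t) > 0$ for every $\omega>0$.

Now let $j$ be large, and let $q \in F_j(S \times B_{\rho_j/20})$. By Proposition \ref{step} (iii), we have $q \in F_i(S \times B_{\rho_i/8})$ for all $i \geq j$. Near $q$, we have $a_i \to 0$ and $v_i \to 0$, and the derivatives of $\beta_i$ tend to $0$. Using Proposition \ref{step} (iv) and Shi's estimates, we conclude that $q \in \Sigma_k$. Finally, $F_j(S \times B_{\rho_j/20})$ contains a ball $B_{g(t)}(p,c)$ for all $t \in [t_j,t_{j+1}]$. \\

\section{Proof of Theorem \ref{main.theorem}}

\label{proof.main}

The two statements in the theorem exclude each other. Let $p \in \Sigma(t_0)$. In view of Corollary \ref{infinite.order}, we may assume that Proposition \ref{asymptotics} applies. Since $\eta_j \to 0$, we have
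\[s_j^2 = (1+o(1)) \, (T-t_j) = 2^{-j+o(j)}.\]
Using (\ref{growth}), we obtain $\rho_j s_j = (T-t_j)^{\frac{1}{d}+o(1)}$.

By the Schwarz lemma, $|a_j(z)| \leq \frac{\delta |z|}{\kappa\rho_j}$. By Proposition \ref{asymptotics} (ii), there is a real point $z$ with $|z| \leq \frac{\kappa\rho_j}{4}$ and $|a_j(z)| \geq c$. The same holds after the restriction which precedes the next step. Therefore, Proposition \ref{step} (iv) implies that
\[c \, \omega \, \rho_j s_j \leq L_\omega(p,t) \leq C \, \rho_j s_j\]
for $t \in [t_j,t_{j+1}]$, provided that $\omega$ is small and $j$ is large. This proves the first part of (i).

Suppose now that $d \geq 3$. Then $\rho_j$ grows exponentially, so $\sum_j \eta_j < \infty$. Consequently, $2^j s_j^2$ has a positive limit, and $\rho_j s_j$ is comparable to $(T-t_j)^{\frac{1}{d}}$. By Proposition \ref{asymptotics} (iii), the polynomials $s_j^{2-d} Q_j$ converge to a nonzero homogeneous polynomial $P$. Thus
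\[s_j^2 \, a_j(z) = P(s_j z) + o(s_j^2) \qquad \text{for } |z| \leq \frac{\kappa\rho_j}{2}.\]
Recall that $\beta_j \to 0$. For $t = t_j+s_j^2\tau$, we define $F_t$ by composing $F_j \circ \varphi_\tau$ with a bounded translation in $z$, chosen so that $p$ lies over the origin, and with the dilation $z \mapsto z/s_j$. The assertion now follows from Proposition \ref{step} (iv). This completes the proof of Theorem \ref{main.theorem}. \\

\textbf{Proof of Corollary \ref{type.II}.}
Let $j$ be large. There is a real point $z$ with $|z| \leq \frac{\kappa\rho_j}{30}$ and $a_j(z) \leq -c$. We recenter the chart at $z$, and we restrict it to a size $\rho$ which is a small fixed multiple of $\rho_j$, so that $|a|,|\beta| \leq \frac{\kappa\delta}{4}$. The new scale satisfies $s^2 \leq (1-\frac{c}{2}) (T-t_j)$.

We take steps with margin $\frac{1}{2}$ until the size $2^{-\frac{i}{2}} \rho$ drops below a large constant $\rho_*$. The sum of the errors is at most $o(1)+C/\rho_*$. In the original variable, the $l$-th step changes $a$ by a factor $2$ and an error term which is holomorphic on $2^{-l} \rho D$ and vanishes at the origin. By the Schwarz lemma, restricting this term to $2^{-i} \rho D$ gains a factor $2^{l-i}/\kappa$. This compensates for the subsequent doublings. Hence $|a| \leq \frac{\delta}{4} + o(1) + C/\rho_*$ throughout, and the same bound holds for $\beta$. So the charts remain admissible.

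The total duration of these steps is at most $(1+o(1)) \, s^2$. Therefore, they can all be taken, and they end at a time $t'$ with $T-t' \geq \frac{c}{4} (T-t_j)$. At that time, the square of the scale is at most
\[C s^2 \rho^{-2} \leq C \, (T-t_j)^{2-\frac{2}{d}}.\]
The assertion follows from (\ref{scalar}).

\section{Proof of Theorem \ref{dimension.theorem}}

\label{proof.dimension}

By Proposition \ref{asymptotics}, a point of $\Sigma(t_0)$ does not admit a chart of order $1$ at any time $t \geq t_0$. This forces the singular points to lie near the critical set of a polynomial.

\begin{lemma}
\label{critical.set}
For each $\omega \in (0,1)$, the following holds if $L \geq C/\omega$. Let $p \in \Sigma(t_0)$ have finite order $d$, and let $F_j$ be the charts in Proposition \ref{asymptotics}. If $j$ is sufficiently large, there is a nonzero homogeneous polynomial $Q$ of degree $d$ such that every $z \in B_{2L}$ with $F_j(S \times \{z\}) \cap \Sigma(t_0) \neq \emptyset$ has distance at most $\omega L$ from the real critical set of $Q$.
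\end{lemma}

\textbf{Proof.}
For $i \geq j$, let $\lambda_i = 2^{\frac{i-j}{2}} L/\rho_i$. The ratios $\lambda_{i+1}/\lambda_i$ are bounded. Fix a small constant $c_0$, depending on $p$, and let $i = i(j)$ be the first index with $\lambda_i \geq c_0$. By (\ref{growth}), we have $i-j \leq C \log \rho_j$, and $\rho_l \geq \rho_j^{\frac{1}{2}}$ for $j \leq l \leq i$. Since $\eta_l \leq C\rho_l^{-c}$, it follows that $\sum_{l=j}^i \eta_l \to 0$ as $j \to \infty$.

Let $q = F_j(y,z)$ with $|z| \leq 2L$. By Proposition \ref{step} (iii), we can follow $q$ through the charts. We obtain $q = F_i(y_i,z_i)$, where
\[\frac{z_i}{\rho_i} = \lambda_i \, \Big ( \frac{z}{L} + o(1) + O \Big ( \frac{1}{L} \Big ) \Big ).\]
The constant in the last term does not depend on $p$, so we may assume that this term is at most $\frac{\omega}{4}$.

Suppose that the assertion fails for infinitely many $j$. After passing to a subsequence, the functions $a_i(\rho_i \, \cdot)$ converge on $\mathbb{B}_{\kappa/2}$ to a nonzero homogeneous polynomial $Q$ of degree $d$. By assumption, we can find points $q \in \Sigma(t_0)$ as above such that $z$ has distance greater than $\omega L$ from the critical set of $Q$. This set is a cone. Hence $\rho_i \, |\nabla a_i(z_i)|$ is bounded from below.

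We recenter the $i$-th chart at $z_i$, and we restrict it to size $\frac{\kappa\rho_i}{60}$. If $c_0$ is small, the Schwarz lemma shows that the resulting chart at $(q,t_i)$ is admissible. It has type $(1,\theta)$ for some $\theta$ independent of $j$, and its precision tends to $0$. Thus it has order $1$ if $j$ is large. This contradicts Proposition \ref{asymptotics}. \\

We now fix $t_0$, an integer $N$, a small number $\omega$, and $L \geq C/\omega$. Let $r(t) = \sqrt{T-t}$. Given $t$, we define $t'$ by $r(t') = 20\omega \, r(t)$. Suppose that $p \in \Sigma(t_0)$ has order $d \leq N$. We claim that the following holds for all $t$ close to $T$:

\begin{itemize}
\item[($\ast$)] The set $\Sigma(t_0) \cap \overline{B}_{g(t)}(p,Lr(t))$ can be covered by $C(N) \, \omega^{1-k}$ sets whose diameter is at most $Lr(t')$ at all times in $[t,t']$. If $k=1$, one set suffices.
\end{itemize}

Indeed, let $t \in [t_j,t_{j+1}]$. The ball in question lies in $F_j(S \times B_{2L})$. The critical set of $Q$ is contained in the zero set of a nonzero polynomial of degree less than $N$. By \cite{Wongkew}, its intersection with $B_{3L}$ can be covered by $C(N) \, \omega^{1-k}$ balls of radius $\omega L$. If $k=1$, the critical set is a single point. By Lemma \ref{critical.set}, our set is covered by the images under $F_j$ of the products of $S$ with the doubled balls. As $j \to \infty$, the rescaled flow on $F_j(S \times B_{4L})$ converges to the shrinking cylinder. So these images have diameter at most $10\omega L s_j \leq Lr(t')$ on the time interval $[t,t']$. This proves ($\ast$).

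Given $t_1<T$, let $E$ be the set of all $p \in \Sigma(t_0)$ of order at most $N$ which satisfy ($\ast$) for every $t \geq t_1$. We cover $E$ by finitely many sets of diameter at most $Lr(t_1)$ at time $t_1$. Each set which meets $E$ is contained in a ball as in ($\ast$). By induction, if $t \geq t_1$ and $r(t) \geq (20\omega)^i \, r(t_1)$, then $E$ can be covered by $C \, (C(N) \, \omega^{1-k})^i$ sets of diameter at most $Lr(t)$, where we take $i \geq 1$ minimal. Moreover,
\[\frac{\log (C(N) \, \omega^{1-k})}{\log \frac{1}{20\omega}} \to k-1 \qquad \text{as } \omega \to 0.\]
Given $\alpha'>k-1$, we choose $\omega$, depending on $N$, so that this quotient is less than $\alpha'$. Letting $t_0$, $t_1$, and $N$ range over countable sets, we obtain the first statement of the theorem. If $k=1$, no set is ever subdivided. Hence $E$ is a finite union of sets of diameter $O(\sqrt{T-t})$. This completes the proof of Theorem \ref{dimension.theorem}.

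\appendix

\section{The spectrum of the linearized step}

Here we verify the fact used in Lemma \ref{contraction}.

\begin{proposition}
\label{spectrum}
The operator $D\Phi(0)$ preserves the subspace $\{a=0, \, \beta=0\}$ of $X$, and its restriction to this subspace has spectral radius less than $1$.
\end{proposition}

\textbf{Proof.}
Let $\pi$ be the orthogonal projection onto the tensors $y \, g_S$, where $y$ is a first spherical harmonic. Note that $\mathscr{L}_{\nabla y}(g_S) = -\frac{1}{m-1} \, y \, g_S$. For tensors which do not depend on $z$, the linearization of (\ref{deturck}) is therefore
\[\partial_\tau h = \frac{1}{1-\tau} \, \Delta_S h - 4(1-\tau) \, \pi h.\]
Here $\Delta_S$ acts as the Lichnerowicz Laplacian of $g_S$ on the spherical component, as the Hodge Laplacian on the mixed component, and as the scalar Laplacian on the axial component. The operator $D\Phi(0)$ is compact, and it is diagonalized by the eigentensors of $\Delta_S$. On an eigentensor with eigenvalue $-\lambda$, it acts by $2^{1-\lambda}$, $2^{\frac{1}{2}-\lambda}$, or $2^{-\lambda}$ in these three cases. On the range of $\pi$, there is an additional factor $e^{-\frac{3}{2}}$.

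On functions, the eigenvalues are $\lambda = 0,\frac{m}{2(m-1)},\frac{m+1}{m-1},\hdots$. On one-forms, we have $\lambda \geq \frac{m}{2(m-1)} > \frac{1}{2}$. On trace-free symmetric two-tensors, $\Delta_S$ equals the rough Laplacian minus $\frac{m}{m-1}$, so $\lambda>1$. On the range of $\pi$, the multiplier is at most $\sqrt{2} \, e^{-\frac{3}{2}} < 1$. Hence every multiplier is less than $1$, except for those of $g_S$ and of the constant axial tensors.

\end{document}
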